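# Ascending chain conditions for $F$-pure pairs and for fourfolds, uniformly in the characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local and global ACC theorems of Hacon, McKernan and Xu for sharply $F$-pure pairs and for globally $F$-split Calabi–Yau pairs. The results hold in every dimension, with no bound on embedding dimension or Cartier index, and the finite sets of coefficients do not depend on the characteristic. The same proof gives the local theorem for all fourfolds in every characteristic, and both theorems for all pairs in large characteristic. It reduces the remaining cases to local uniformization. The minimal model program is not used.

## 1. Introduction

Shokurov [Sho] predicted that log canonical thresholds in a fixed dimension satisfy the ascending chain condition (ACC). In characteristic zero this was proved for smooth varieties in [dFEM] and in general in [HMX]. The core of [HMX] consists of two finiteness statements, Theorems 1.4 and 1.5 there. We study the following form of them in positive characteristic. A *log canonical center* means the center of a divisor with log discrepancy zero.

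**Conjecture 1.1.** *Fix $n\ge1$ and a set $I\subseteq(0,1]$ satisfying the descending chain condition (DCC). There is a finite set $I_0$ with the following property. Let $(X,\Delta)$ be a log canonical pair of dimension at most $n$, with coefficients in $I$, over an algebraically closed field of characteristic $p>0$.*

1. *A component of $\Delta$ containing a log canonical center $Z$ has its coefficient in $I_0$.*
2. *If $X$ is projective and $K_X+\Delta\sim_{\mathbb R}0$, then every coefficient of $\Delta$ lies in $I_0$.*

The known results rely on the minimal model program. They cover surfaces [Ale, Das] and log canonical thresholds of threefolds with $p>5$ [Bir, Wal1]. Recent work on fourfolds applies the ACC at points of codimension three [Wal2]. For $F$-pure thresholds in a fixed characteristic, Sato proved the ACC on a fixed strongly $F$-regular germ [Sat1], answering a question in [BMS], and then in bounded embedding dimension [Sat2]. These theorems cannot be uniform in $p$: a cusp has $F$-pure threshold $5/6-1/(6p)$ when $p\equiv5\pmod 6$.

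We write $\mathrm{LU}(p,d)$ for local uniformization of real valuations in characteristic $p$ and dimension at most $d$ (Definition 2.2).

**Theorem 1.2.** *There are a finite set $I_0$ and an integer $p_0$, depending only on $n$ and $I$, for which Conjecture 1.1 (1) holds in each of the following cases:*

- *(a) $(X,\Delta)$ is sharply $F$-pure at the generic point of $Z$;*
- *(b) $Z$ has codimension at most four, for example $\dim X\le4$;*
- *(c) $p\ge p_0$;*
- *(d) $\mathrm{LU}(p,n-1)$ holds.*

**Theorem 1.3.** *There are a finite set $I_0$, an integer $p_0$ and $\epsilon>0$, depending only on $n$ and $I$, for which Conjecture 1.1 (2) holds in each of the following cases:*

- *(a) $(X,\Delta)$ is globally sharply $F$-split;*
- *(b) $\dim X\le3$;*
- *(c) $p\ge p_0$;*
- *(d) $\mathrm{LU}(p,n)$ holds.*

*In these cases no log discrepancy of $(X,\Delta)$ lies in $(0,\epsilon)$. In case (a) it suffices to assume $K_X+\Delta\equiv0$.*

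A threshold $t=\operatorname{lct}(X,\Delta;M)$ is *computed by a divisor* if $\operatorname{Supp}M$ contains a log canonical center of $(X,\Delta+tM)$.

**Corollary 1.4.** *Let $\Delta$ and the effective $\mathbb R$-Cartier divisor $M$ have coefficients in fixed DCC sets. Consider the thresholds $t=\operatorname{lct}(X,\Delta;M)$ computed by a divisor, in all positive characteristics together. Those with $\dim X\le4$ satisfy the ACC. For each $n$, so do those with $\dim X\le n$ and $(X,\Delta+tM)$ sharply $F$-pure.*

We do not prove Conjecture 1.1 in full, nor that every threshold is computed by a divisor. Cases (a)–(c) are unconditional, and no log resolution of the given pair is assumed. By spreading out a log resolution, case (c) also recovers the ACC for thresholds in characteristic zero. This is a proof by Frobenius methods, in the spirit of the question closing [Sat1].

All these results come from one statement about graded rings preserved by a Cartier operator. We call them *Cox data* (Definition 3.1). They need not be Noetherian. A Cox datum has a function field $L$, a ground field $K$, and a distinguished coefficient $d_1\in I$.

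**Main Theorem.** *Fix $n$ and $I$. There are a finite set $I_0$ and an integer $p_0$ with the following property. Consider a proper Cox datum with $\operatorname{trdeg}_kL\le n$. If it is split, or $p\ge p_0$, or $\mathrm{LU}(p,\operatorname{trdeg}_KL)$ holds, then $d_1\in I_0$.*

The proof has three parts. In Section 3, passing to an associated graded ring replaces the extraction of a divisor, and a peak point argument replaces Shokurov's formula for the different. In Section 4 we find a fibration with birationally bounded generic fiber, to which the Cartier operator passes at negligible cost. In Section 5 we take an ultraproduct of these fibers. An increasing sequence of coefficients would give a numerically trivial divisor violating a maximum principle. Local uniformization is needed only for valuations of the limit fiber, and a Frobenius splitting forces the relevant ones to be Abhyankar.

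Reduction to a birationally bounded family follows the strategy of [HMX]. The ultraproducts follow [BMS, Sat1]. The fibration is modeled on the differentiation method of [EKL, HK, AI], and its compatibility with the Cartier operator on $F$-adjunction [Sch].

## 2. Preliminaries

### 2.1. Forms and valuations

Throughout, $k$ is algebraically closed of characteristic $p>0$, and $q=p^e$. Let $L/k$ be finitely generated of transcendence degree $N$. A *form* is an element of $\Omega^N_{L/k}$. For $x=(x_1,\dots,x_N)$ put $dx=\bigwedge dx_l$ and $\operatorname{dlog}x=dx/\prod x_l$.

Let $\mathsf C$ be the Cartier operator. If $x$ is a $p$-basis and $y=\sum_{0\le\alpha_l<q}y_\alpha^qx^\alpha$, then
$$\mathsf C^e(y\operatorname{dlog}x)=y_0\operatorname{dlog}x,\qquad y_\alpha\,dx=\mathsf C^e(y\,x^{q-1-\alpha}dx).\tag{2.1}$$

For a real valuation $w$ of $L/k$ define
$$w(\eta)=\sup_x w(\eta/\operatorname{dlog}x)\in\mathbb R\cup\{\infty\},$$
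where $x$ runs over all $p$-bases. This is the additive version of the Kähler seminorm of [Tem]; compare also [Can]. It extends to formal products $y\eta$ with $y\in L^\times\otimes\mathbb R$. Divisorial valuations $E$ are normalized to have value group $\mathbb Z$. Since logarithmic forms have at most simple poles, $E(\eta)=1+\operatorname{ord}_E\eta$.

**Lemma 2.1.** *We have $w(\mathsf C\eta)\ge w(\eta)/p$.*

*Proof.* We may assume that $w$ is finite on nonzero forms. Fix $\delta>0$. We choose a $p$-basis inductively.

Let $L_j=L^p(x_1,\dots,x_{j-1})$ and take $z\notin L_j$. The number $s=\sup_{a\in L_j}w(z-a)$ is finite, because $dx_1\wedge\dots\wedge dx_{j-1}\wedge d(z-a)$ is nonzero and independent of $a$. Choose $x_j=z-a$ with $w(x_j)>s-\delta$.

Let $\xi$ have degree less than $p$ over the completion of $L_j$. All conjugates of $\xi$ are equidistant from the purely inseparable element $x_j$. Taking their mean gives $w(x_j-\xi)\le s$. Hence $w(x_j-\xi)\le\min\{w(x_j),w(\xi)\}+\delta$. Factoring polynomials of degree less than $p$ and using induction on $j$, we get
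$$w\Big(\sum y_\alpha^px^\alpha\Big)\le\min_\alpha w(y_\alpha^px^\alpha)+Np\delta .$$
So each derivation $x_l\partial/\partial x_l$ lowers values by at most $Np\delta$, and $0\le w(\operatorname{dlog}x)\le N^2p\delta$. Apply (2.1) and let $\delta\to0$. ∎

### 2.2. Local uniformization

**Definition 2.2.** Let $F/K$ be finitely generated and let $u$ be a real valuation of $F/K$. We call $u$ *uniformizable* if every finite subset of $F^\times$ consists of units times Laurent monomials in regular parameters of some regular local ring. This ring is to be essentially of finite type over $K$, have fraction field $F$, and be dominated by $u$.

The statement $\mathrm{LU}(p,d)$ says that every $u$ is uniformizable when $K$ is $F$-finite of characteristic $p$ and $\operatorname{trdeg}_KF\le d$.

**Proposition 2.3.** *The valuation $u$ is uniformizable if $\operatorname{char}K=0$ [Hir], if $\operatorname{trdeg}_KF\le3$ [CP, CJS], or if $u$ is Abhyankar [Cut].*

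Here Abhyankar means that the rational rank and the residual transcendence degree add up to $\operatorname{trdeg}_KF$. The field $K$ is arbitrary in the last two cases.

### 2.3. Ultraproducts

Fix a non-principal ultrafilter on $\mathbb N$. We write a sequence of objects without its index $i$, and a statement about it is meant for almost all $i$. *Standard* means independent of $i$. A number $s$ is *limited* if it has a standard bound, and then $\operatorname{st}s$ denotes its limit along the ultrafilter. It is *infinitesimal* if $\operatorname{st}s=0$.

**Lemma 2.4.** *Let $s=\sum n_jd_j\le1$, with $d_j\in I$ and integers $n_j\ge0$. Then $s\le\operatorname{st}s$. The inequality is strict if $n_1\ge1$ and $d_1$ increases strictly with $i$.*

*Proof.* Finite sums of elements of $I$ form a DCC set, so they cannot approach a limit from above. For the second assertion apply this to $s-d_1$. ∎

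Let $K$ be an ultraproduct of fields $K_i$ and let $X$ be a finite set of variables. By [DS, §2], the ultraproduct of the $K_i(X)$ is a regular extension of $K(X)$, and primes of $K[X]$ extend to primes of the ultraproduct of the $K_i[X]$. Thus finitely many integral $K$-varieties, morphisms, functions and prime divisors spread out to almost all $K_i$. Multiplicities, smoothness, ampleness and intersection numbers are preserved.

## 3. Variants of Cox rings

In this section we define Cox data, attach them to pairs, and construct the valuations that serve as their prime divisors.

Let $\mathbb L=L[T_1^{\pm1},\dots,T_r^{\pm1}]$, graded by $\mathbb Z^r$. A graded subring is *birational* if every homogeneous element of $\mathbb L$ is a quotient of two of its homogeneous elements. We identify a form $\eta$ on $L$ with $\eta\wedge\operatorname{dlog}T$, and give $T^\chi\eta$ the degree $\chi$. Then $\mathsf C(T^\chi\eta)$ is $T^{\chi/p}\mathsf C\eta$ if $p\mid\chi$, and zero otherwise.

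A *graded valuation* is a function $w(yT^\chi)=w(y)+\lambda(\chi)$, where $w$ is a real valuation of $L/k$ and $\lambda$ is linear. It extends to homogeneous forms, and Lemma 2.1 still holds. Let $\nu(w)$ be the positive generator of its value group if there is one, and $0$ otherwise.

**Definition 3.1.** Let $R\subseteq L$ be a local ring essentially of finite type over $k$. A *Cox datum* over $R$ consists of:

1. a birational graded $R$-subalgebra $S\subseteq\mathbb L$;
2. a nonzero homogeneous form $\omega$, of degree $\kappa$, such that $\varphi(y)=\mathsf C(y\omega)/\omega$ maps $S$ to $S$;
3. finitely many nonzero homogeneous $f_j\in S$ and reals $d_j>0$ with $\sum d_j\deg f_j=\kappa$, where $d_j\in I$ unless $f_j$ is a unit.

Put $\omega_\Delta=\omega/\prod f_j^{d_j}$, which has degree zero, and $a(w)=w(\omega_\Delta)$. We require $a(E)\ge0$ for every divisorial valuation $E$ of $L$ that is nonnegative on $R$.

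The datum is *split* if $\varphi^e(Y)=1$ for some $e\ge1$ and some homogeneous $Y\in S$ with $Y/\prod f_j^{(q-1)d_j}\in R^\times\otimes\mathbb R$.

Let $\mathcal C\subseteq\mathbb R^r$ be the convex cone generated by the degrees occurring in $S$, and put $\vartheta=\deg f_1$. The datum is *proper* if $R$ is a field $K$ and, for each $\chi\in\mathbb Z^r$, we have $\chi-s\vartheta\notin\mathcal C$ for all large integers $s$.

**Lemma 3.2.** *Let $E$ be a divisorial valuation of $L$ dominating $R$, with $a(E)=0$. Set $E(T_l)=0$. Then $\operatorname{gr}_ES$, with the initial forms of $\omega$ and the $f_j$, is a Cox datum over the residue field of $R$. Its function field is the residue field of $E$. Splitness and properness are preserved.*

*Proof.* Choose a uniformizer $\pi$ and lifts $z$ of a $p$-basis of the residue field. Initial forms of forms are taken with respect to $\operatorname{dlog}(\pi,z,T)$. The initial forms of $(\pi,z,T)$ are again a $p$-basis. So (2.1) shows that $\mathsf C^e(\operatorname{in}\eta)=\operatorname{in}(\mathsf C^e\eta)$ if $E(\mathsf C^e\eta)=E(\eta)/q$, and $\mathsf C^e(\operatorname{in}\eta)=0$ otherwise. This gives condition (2). Condition (3) follows from $a(E)=0$.

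In the split case $E(Y\omega)=qE(\omega)$, so $\operatorname{in}Y$ splits the new datum. Properness is preserved because the new cone projects to the old one.

Let $E'$ be a divisorial valuation of the residue field of $E$, trivial on that of $R$. The composite of $E$ and $E'$ has a center of codimension two on a model over $R$ on which $E$ is a divisor. By embedded resolution for excellent surfaces, we may assume that the local ring there is regular with parameters $\pi,\pi'$, that $E=\{\pi=0\}$, and that the divisor of $\omega_\Delta$ is supported on $\{\pi\pi'=0\}$. Then $E'(\operatorname{in}\omega_\Delta)=a(\operatorname{ord}_{\pi'})\ge0$. ∎

**Proposition 3.3.** *Each of the following numbers is the coefficient $d_1$ of a proper Cox datum with $\operatorname{trdeg}_kL\le n$.*

1. *A coefficient as in Conjecture 1.1 (1). Here $\operatorname{trdeg}_KL=\operatorname{codim}Z-1$.*
2. *A coefficient as in Conjecture 1.1 (2). Here $K=k$ and $L=k(X)$.*
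3. *The number $1-a$, adjoined to $I$, where $a\in(0,1)$ is a log discrepancy of a pair as in (2).*

*The datum is split in case (a) of Theorems 1.2 and 1.3.*

*Proof.* In case (1), replace $X$ by the spectrum of the local ring $(R,\mathfrak m)$ at the generic point of $Z$. Otherwise let $R=k$. Choose a nonzero form $\eta$, put $K_X=\operatorname{div}\eta$, and write $K_X+\Delta=\operatorname{div}\theta$ with $\theta=\prod\theta_l^{c_l}$ and $c_l>0$. In case (3), count the given divisor among the prime divisors of $X$, with coefficient $1-a$ in $\Delta$. The equality $K_X+\Delta=\operatorname{div}\theta$ persists.

Let $\mathbb Z^r$ be generated by finitely many prime divisors. We choose them to support $K_X$, $\Delta$, each $\operatorname{div}\theta_l$, and an ample divisor if $X$ is projective. Put
$$S=\bigoplus_{D\in\mathbb Z^r}\{y:\operatorname{div}y+D\ge0\}\,T^D,\qquad \omega=T^{-K_X}\eta .$$
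Each prime divisor $P$ gives a graded valuation $w_P(yT^D)=\operatorname{ord}_Py+\operatorname{coeff}_PD$. The module $S\omega$ is defined by the conditions $w_P>0$, so it is stable under $\mathsf C$.

For the $f_j$ take $T^{D_j}$, where $\Delta=\sum d_jD_j$, together with the units $\theta_lT^{-\operatorname{div}\theta_l}$ with coefficients $c_l$. Then $\omega_\Delta=\eta/\theta$, so $a(E)$ is the log discrepancy. In cases (2) and (3) the datum is proper, since orders of vanishing of sections of $mD$ grow at most linearly in $m$.

In case (1), apply Lemma 3.2 to a divisor $E$ with center $\mathfrak m$ and $a(E)=0$. Let $P$ be the ideal of $D_1$. The ring $R$ is analytically irreducible, so the linear Chevalley theorem [HKV, §2] gives $h$ with $P^{(hm)}\subseteq\mathfrak m^m$ for all $m$. Fix $(D,b)\in\mathbb Z^r\times\mathbb Z$ and $y_D\ne0$ with $\operatorname{div}y_D\ge D$. If $\operatorname{div}y+m(D-sD_1)\ge0$ and $E(y)=mb$, then $yy_D^m\in P^{(ms)}$ has value $m(b+E(y_D))$. This bounds $s$, which proves properness.

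Finally, a sharp Frobenius splitting is given by $y$ with $\mathsf C^e(y\eta)=\eta$ and $\operatorname{div}y\ge(q-1)(K_X+\Delta)$. If $X$ is projective and $K_X+\Delta\equiv0$, equality must hold; in particular $K_X+\Delta\sim_{\mathbb Q}0$. In case (1), Lemma 2.1 gives $E(y)\le(q-1)E(\eta)=(q-1)E(\theta)$, which again forces equality. Hence $y/\theta^{q-1}\in R^\times\otimes\mathbb R$, and $Y=yT^{-(q-1)K_X}$ splits the datum. ∎

Keep $\omega$ and $\varphi$ as above. Let $A\subseteq\mathbb L$ be a birational graded $k$-algebra. Suppose that $\varphi^{e_0}(gA)\subseteq A$ for some $e_0\ge1$ and some nonzero homogeneous $g\in A$. Put $\ell(w)=w(g)/(p^{e_0}-1)$.

**Definition 3.4.** A graded valuation $w$ is *extremal* for $(A,g)$ if $w\ge0$ on $A$ and $w(\omega)\le\nu(w)+\ell(w)$.

If $S\subseteq A$ and $w$ is extremal with $w(\omega)>2\ell(w)$, then $w(\omega)$ is a positive multiple of $\nu(w)$ smaller than $2\nu(w)$. Therefore
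$$w(\omega)=\nu(w),\qquad \frac{a(w)}{\nu(w)}=1-\sum n_jd_j,\qquad n_j=\frac{w(f_j)}{\nu(w)}\in\mathbb Z_{\ge0}.\tag{3.1}$$
This is our formula for the different. The next result provides enough extremal valuations. Step 2 of its proof is the usual argument for Bauer's minimum principle.

**Proposition 3.5.** *Let $y\in\mathbb L$ be homogeneous, with $w(y)\ge0$ for all extremal $w$. Then there is a nonzero homogeneous $c\in A$ such that $cy^j$ is integral over $A$ for all $j\ge1$.*

*Proof.* All elements below are homogeneous. Choose $c$ so that $A_c=A[1/c]$ contains $y$, $g^{-1}$ and a ring $B[T^{\pm1}]$. Here $B$ is a smooth $k$-algebra with fraction field $L$, whose canonical module is generated by $T^{-\kappa}\omega$.

Let $W$ be the space of graded semivaluations of $A_c$ that are nonnegative on $A$ and satisfy $w(c)=1$. The value $\infty$ is allowed, so $W$ is compact for pointwise convergence.

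**Step 1.** If $z\in A_c$ is positive on $W$, then $z$ is integral over $A$. Otherwise some Krull valuation $v$ is nonnegative on $A$ and negative on $z$. Then $v(c)>0$, and $w(z')=\sup\{t\in\mathbb Q:v(z')\ge tv(c)\}$ defines a point of $W$ with $w(z)\le0$.

Next, for $e_0\mid e$ and $z\in A_c$,
$$w(z)>(q-1)\ell(w)\text{ on }W\quad\Longrightarrow\quad w(\varphi^ez)\ge0\text{ on }W.\tag{3.2}$$
To see this, put $g_e=g^{(q-1)/(p^{e_0}-1)}$. The map $\psi=\varphi^e(g_e\,\cdot\,)$ preserves $A$, and $z'=z/g_e$ is integral over $A$. The conductor $\mathfrak c$ of $A[z']$ in $A$ contains a power of $c$. We have $\psi(\mathfrak c)\subseteq\mathfrak c$, because $\psi(b)z'^j=\psi(bz'^{qj})$. Hence $b\psi(z')=\psi(b^qz')\in\mathfrak c$ for $b\in\mathfrak c$. So a fixed power of $c$ multiplies all powers of $\psi(z')$ into $A$, which proves (3.2).

**Step 2.** Let $\mathcal P$ be the cone of functions $w\mapsto w(s)/m$ on $W$, with $0\neq s\in A_c$ and $m\ge1$. They are continuous and bounded below, and they include the rational constants.

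Call a nonempty closed set $F\subseteq W$ a *peak set* if the following holds. For every open $U\supseteq F$ and every $\epsilon>0$, some nonnegative member of $\mathcal P$ is at most $\epsilon$ on $F$ and at least $1$ outside $U$. Intersections of chains of peak sets are peak sets.

Suppose that $f\in\mathcal P$ has finite minimum $\mu$ on a peak set $F$. We show that its set $F'$ of minimizers is a peak set. Given an open $U'\supseteq F'$, choose a rational $\delta>0$ with $f>\mu+\delta$ on $F\setminus U'$, and a rational $\mu'\in(\mu-\epsilon\delta,\mu)$. Put $f_1=(f-\mu')/\delta$. Then
$$U=\{f_1>0\}\cap(U'\cup\{f_1>1\})$$
is a neighborhood of $F$. Add to $f_1$ a nonnegative member of $\mathcal P$ that is small on $F$ and sufficiently large outside $U$. The sum has the required properties for $F'$ and $U'$.

Minimal peak sets are therefore points. If $y\ge0$ on $W$, Step 1 proves the proposition. Otherwise there is a peak point $w$ with $w(y)<0$. It remains to show that $w$ is an extremal valuation.

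**Step 3.** Define $\nu(w)$ using the finite values of $w$. Let $z_1,\dots,z_{N+r}\in A_c$, and suppose that $J=dz/\omega$ equals $J'/J''$, where $J',J''\in A$ have finite value. We claim that for real numbers $\xi_l\le w(z_l)$,
$$\tau:=\sum\xi_l-w(J)\le\nu(w)+\ell(w).\tag{3.3}$$

Suppose not. The finite values on $A_c$ form a semigroup containing $\mathbb Z$, so their closure is a group. By compactness there are $\delta>0$ and a finite subset $\mathcal B\subseteq J''A_c$ such that each $t\in[0,1]^{N+r}$ admits $b\in\mathcal B$ with
$$\ell(w)+\delta<w(b)+t\cdot\xi<\tau-\delta .$$
Choose a neighborhood $U$ of $w$ on which $w'(b)$, $w'(z_l)$ and $-\ell(w')$ exceed $w(b)$, $\xi_l$ and $-\ell(w)$, respectively, up to the error $\delta/(2N+2r+4)$. Fix a large constant $M$, depending only on lower bounds for these functions on $W$. Take a peak function $w'(s)/m$ for $U$ whose value at $w$ is less than $\delta/(2M)$.

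For large $e$ divisible by $e_0$, expand $\sigma=s^{\lceil Mq/m\rceil}=\sum\sigma_\alpha^qz^\alpha$. By (2.1),
$$bJ\sigma_\alpha=\varphi^e\big(b^qJ\sigma z^{q-1-\alpha}\big).$$
In particular, each $\sigma_\alpha$ lies in the localization of $A$ on which $w$ is defined. Choose $\alpha$ with $qw(\sigma_\alpha)+\alpha\cdot\xi\le w(\sigma)$, and choose $b$ for $t=(q-1-\alpha)/q$.

The argument of $\varphi^e$ satisfies the hypothesis of (3.2). On $U$ this follows from the choice of $b$, and outside $U$ from $w'(\sigma)\ge Mq$. However,
$$w(bJ\sigma_\alpha)\le w(b)+t\cdot\xi-\tau+w(\sigma)/q+O(1/q)<0 .$$
This contradiction proves (3.3).

If $w$ had a nonzero kernel, that kernel would meet $B$ in a nonzero prime. Take a differential basis of $B$ at this prime with first member in the prime, and append the $T_l$. Then $\xi_1$ may be arbitrarily large, contradicting (3.3). So $w$ is a valuation. By multilinearity of $\operatorname{dlog}$, (3.3) now gives $w(\omega)\le\nu(w)+\ell(w)$. ∎

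## 4. Boundedness of a generic fiber

Fix a proper Cox datum, and a rational number $\gamma$ with $0<\gamma\le\min I$. In this section we choose a degree with bounded Seshadri constant and construct a fibration from it.

Let $(O,\mathfrak m)$ be the local ring of $L\otimes_kL$ at the diagonal. It is regular of dimension $N$. A subspace $V\subseteq L$ *separates $j$-jets* if $L\otimes_kV$ surjects onto $O/\mathfrak m^{j+1}$. Equivalently, a finite-dimensional subspace of $V$ separates $j$-jets at a general closed point of a model. We use the same term for subspaces of $LT^\chi$.

For a rational point $\chi$ of the interior $\mathcal C^\circ$, let $\varepsilon(\chi)$ be the supremum of $j/m$ such that $S_{m\chi}$ separates $j$-jets. Every nonzero homogeneous element of $S$ divides a nonzero element of some $S_{m\chi}$. Hence the ratios of elements of $S_{m\chi}$ exhaust $L$ as $m$ varies, and $\varepsilon(\chi)>0$. The function $\varepsilon$ is homogeneous and superadditive, and it does not decrease when a rational point of $\mathcal C$ is added.

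The next lemma uses the Cartier operator as in [MS].

**Lemma 4.1.** *If $\chi\in\mathcal C^\circ$ is integral and $\varepsilon(\chi)>N+j$, then $S_{\chi-\kappa}$, $S_\chi$ and $S_{\chi+\kappa}$ separate $j$-jets.*

*Proof.* Since $\kappa\in\mathcal C$, it suffices to treat $S_{\chi-\kappa}$. Choose $m$ such that $S_{m\chi}$ separates jets of order greater than $(N+j)m$. Each residue class modulo $m$ contains some $m'$ with $S_{m'\chi-\kappa}\ne0$. Thus $S_{q\chi-\kappa}$ separates $(N+j)q$-jets for large $q$.

Let $z$ be local coordinates at a general closed point, and let $|\alpha|\le j$. Take a form in $T^{-q\chi}S_{q\chi-\kappa}\omega$ with the same $(N+j)q$-jet as $z^{q\alpha+q-1}dz$. Its image under $\mathsf C^e$ lies in $T^{-\chi}S_{\chi-\kappa}\omega$ and has $j$-jet $z^\alpha dz$. ∎

**Proposition 4.2.** *Put $B_0=2(N+1)/\gamma$. At least one of the following holds.*

1. *We have $\sum n_jd_j=1$ for integers $n_j\ge0$ with $n_1\ge1$, where the sum involves only non-units $f_j$.*
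2. *For every $t$ there are an integral $\beta\in\mathcal C^\circ$ and an integer $j\ge0$ with*
$$N+1<\varepsilon(\beta)\le N+1+B_0,\qquad \varepsilon(\beta+j\vartheta)>t .$$

*Proof.* Fix an integral $\chi\in\mathcal C^\circ$. By properness, $s_*=\sup\{s:\chi-s\vartheta\in\mathcal C\}$ is finite. The function $\varepsilon(\chi-s\vartheta)$ is concave and positive on the rational numbers $s<s_*$.

Suppose that it is everywhere at most $B_0(s_*-s)$. Then it is $B_0$-Lipschitz. Take $m$ large, and let $j$ be the largest integer with $m\chi-j\vartheta\in\mathcal C^\circ$ and $\varepsilon(m\chi-j\vartheta)>N+1$. Then $\beta=m\chi-j\vartheta$ satisfies (2).

Otherwise, by concavity, the function exceeds $B_0(s_*-s)$ for all $s$ near $s_*$. Choose a large integer $m$ and an integer $j$ with $ms_*\le j\le ms_*+\gamma/2$. Put $\beta_0=m\chi-j\vartheta$, which is not in $\mathcal C^\circ$. Since $\kappa-\gamma\vartheta\in\mathcal C$,
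$$\varepsilon(\beta_0+\kappa)\ge\varepsilon(\beta_0+\gamma\vartheta)>N+1 .$$
By Lemma 4.1, $S_{\beta_0}$ separates $1$-jets. So $\beta_0$ is a boundary point of $\mathcal C$. A supporting linear function at $\beta_0$ is positive on $\vartheta$, because $\beta_0+\gamma\vartheta\in\mathcal C^\circ$.

Let $A$ be the localization of $S$ at all nonzero elements of the $S_{m\beta_0}$, $m\ge1$. The supporting function shows that $f_1^{-1}$ fails the conclusion of Proposition 3.5 for $(A,1)$. So there is an extremal $w$ with $w(f_1)>0$. It is trivial on the field generated by ratios of elements of $S_{\beta_0}$, and hence on the algebraic extension $L$. Thus $a(w)=0$ and $w(\omega)>0$, and (3.1) gives (1). ∎

For the rest of the section fix $\beta$ as in (2); in particular $N\ge1$. By Lemma 4.1 we can choose nonzero $s_0\in S_\beta$, $s_1\in S_{\beta-\kappa}$ and $s_2\in S_{\beta+\kappa}$. Put
$$V_m=S_{m\beta}/s_0^m\subseteq L,\qquad J_m=L\otimes_kV_m\subseteq O,\qquad \omega_0=s_1\omega/s_0,\qquad\omega_1=s_0\omega/s_2 .$$
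The $V_m$ increase with $m$, and $V_1$ contains a $p$-basis $x$ of $L$. Write $\omega_0=b\,dx$ and $\omega_1=b'dx$, so that $b/b'\in V_2$.

Stability of $S$ under $\varphi$ gives $\mathsf C^e(V_{qm-1}\omega_0)\subseteq V_{m+1}\omega_1$. By (2.1),
$$y\in V_q\quad\Longrightarrow\quad yb=\sum y_\alpha^qx^\alpha\ \text{ with }\ y_\alpha\in b'V_{N+2}.\tag{4.1}$$
Applying this to $y$ and to $1$ shows that $V_{N+2}$ generates the field $L$.

Let $\mathfrak a_t\subseteq O$ be generated by all $G\in J_m$, $m\ge1$, with $\operatorname{ord}_{\mathfrak m}G\ge tm$. The function $d(t)=\dim O/\mathfrak a_t$ is nondecreasing.

**Lemma 4.3.** *Let $\mathfrak q\subseteq O$ be prime and let $\tau>0$. Suppose that finitely many $G_l\in J_{m_l}$ with $\operatorname{ord}_{\mathfrak q}G_l\ge\tau m_l$ generate a $\mathfrak q$-primary ideal of $O_{\mathfrak q}$. Then there is $m_0$ with the following property. For every $m$ and every ideal $\mathfrak b\supseteq\m}^{}$ replaced by $\mathfrak b\supseteq\mathfrak q^{\lceil\tau m\rceil}$ of $O_{\mathfrak q}$, the module $O_{\mathfrak q}/\mathfrak b$ has a composition series whose factors are generated by elements of $J_{m+m_0}$.*

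*Proof.* Up to a unit, each element of $O_{\mathfrak q}$ lies in some $J_m$. So the factors of a composition series of $O_{\mathfrak q}/(G_l)$ have generators $e_j$ in some $J_{m_0}$. The products $e_jG^\alpha$ generate the factors of a refinement of the $(G_l)$-adic filtration, and these factors are simple or zero. The products with $\sum\alpha_lm_l\ge m$ lie in $\mathfrak b$, and the others lie in $J_{m+m_0}$. ∎

Taking $\mathfrak q=\mathfrak m$ shows that $d(t)\ge1$ whenever $t>\varepsilon(\beta)$. Fix an integer $t_1>\varepsilon(\beta)$, and put $t_2=2(t_1(N+2)+N+1)$.

**Lemma 4.4.** *Let $\mathfrak p\supseteq\mathfrak a_{t_1}$ be prime. If $G\in J_m$ has $\operatorname{ord}_{\mathfrak m}G\ge tm$ with $t\ge t_2$, then $\operatorname{ord}_{\mathfrak p}G\ge tm/t_2$.*

*Proof.* For large $q$ put $j=\lfloor t_2q/(tm)\rfloor$. Then $G^j\in J_q$ has order at least $t_2q/2$, so it lies in $(\mathfrak m^{t_1(N+2)})^{[q]}$. Expand
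$$G^j(1\otimes b)=\sum G_{\alpha\alpha'}^q\,(x^\alpha\otimes x^{\alpha'}).$$
The $G_{\alpha\alpha'}$ lie in $\mathfrak m^{t_1(N+2)}$, and by (4.1) they lie in $(1\otimes b')J_{N+2}$. Hence they belong to $\mathfrak a_{t_1}$, and $G^j\in\mathfrak p^q$. ∎

**Proposition 4.5.** *Suppose that $d(t_1)=d(\Lambda)=d$, where $\Lambda\ge t_1t_2$. There are a field $K\subseteq K'\subseteq L$ with $\operatorname{trdeg}_{K'}L=d\ge1$ and a constant $C=C(N,t_1)$ such that the following hold after reordering $x$.*

1. *We have $[L:K'(x_1,\dots,x_d)]\le C$. Every element of $K'V_m$ satisfies an irreducible equation over $K'[x_1,\dots,x_d]$ whose coefficients have degree at most $Cm$.*
2. *For every large $q$ there are an integer $1\le m\le Cq/\Lambda$ and $g_q\ne0$ with $g_qK'\subseteq K'^qV_m$.*

*Moreover, if $V\subseteq L$ separates $t$-jets, then $\dim_{K'}K'V>t$.*

*Proof.* Choose a prime $\mathfrak p\supseteq\mathfrak a_{t_1}$ with $\dim O/\mathfrak p=d$. It is minimal over $\mathfrak a_t$ for $t_1\le t\le\Lambda$. Define
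$$K'=\{y\in L:y\otimes1-1\otimes y\in\mathfrak p\}.$$
This field contains $K$, because for $y\in K$ all powers of $y\otimes1-1\otimes y$ lie in $J_1$. It is algebraically closed in $L$. For $p$-th roots this holds because $\mathfrak p$ is prime. For a separable element, $y\otimes1-1\otimes y$ divides its equation modulo $\mathfrak p$ with a unit cofactor.

**Step 1.** We show that $\operatorname{trdeg}_{K'}L=d$. The inequality $\ge$ is clear.

Let $\Omega$ be algebraically closed of infinite transcendence degree over $k$. An embedding $\xi:L\to\Omega$ is a point of $\operatorname{Spec}(\Omega\otimes_kL)$. Let $B_\xi(t)$ be the common zero set of all $G\in\Omega\otimes V_m$ with $\operatorname{ord}_\xi G\ge tm$. Let $Y$ be a $d$-dimensional component of $B_\xi(t_1)$ through $\xi$ that lies over $\mathfrak p$. It is also a component of $B_\xi(t_1t_2)$.

Let $\zeta\in Y(\Omega)$ be generic over the algebraic closure of $\xi(L)$. Lemma 4.4 gives $B_\zeta(t_1)\subseteq B_\xi(t_1t_2)$. Thus $B_\zeta(t_1)$, which has dimension $d$ at $\zeta$, coincides with $Y$ near $\zeta$. The points $\xi$ and $\zeta$ are conjugate under $\operatorname{Aut}(\Omega/k)$. So $B_\xi(t_1)$ has a single component through $\xi$, and every automorphism taking $\xi$ to $\xi$ or to $\zeta$ preserves $Y$.

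Consequently a Frobenius power of the field of definition of $Y$ equals $\xi(K_2)$ for a subfield $K_2\subseteq L$, and $\xi=\zeta$ on $K_2$. Hence $K_2\subseteq K'$. Since $\xi\in Y$, we have $\operatorname{trdeg}_{K_2}L\le d$, as required.

In particular $\mathfrak p$ corresponds to the unique minimal prime of $L\otimes_{K'}L$. The last assertion of the proposition follows because $O/(\mathfrak p+\mathfrak m^{t+1})$ has length greater than $t$.

**Step 2.** Let $r_m$ be the $L$-dimension of the image of $J_m$ in $O/\mathfrak p$. By Lemma 4.4, we can apply Lemma 4.3 to generators of $\mathfrak a_{t_2}$, with $\mathfrak q=\mathfrak p$ and $\tau=1$. Multiply the resulting generators by $J_m$. For large $m$, this shows that the image of $J_{3m}$ in $O_{\mathfrak p}/\mathfrak p^m$ has dimension at least $r_mm^{N-d}/(N-d)!$.

By Lemma 4.4 again, that dimension is at most the length of $O/\mathfrak m^{3t_2m}$. Thus $r_m\le C_1m^d$ for large $m$, with $C_1=C_1(N,t_1)$.

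Let $L'=\operatorname{Frac}(O/\mathfrak p)$, regarded as an extension of the first copy of $L$, and write $\bar y$ for the image of $1\otimes y$. Suppose that $y_l\in K'V_{m_l}$ form a transcendence basis of $L/K'$. Multiply a basis of $L'/L(\bar y)$, taken from some $J_{m_0}$, by the monomials $\bar y^\alpha$ with $\alpha_l\le m/m_l$. Comparing with $r_{dm+m_0}$ gives
$$[L':L(\bar y_1,\dots,\bar y_d)]\le C_1d^d\prod m_l .\tag{4.2}$$

Order $x$ so that $x_1,\dots,x_d$ is a transcendence basis of $L/K'$. An irreducible relation over $K'$ between $y\in L$ and $x_1,\dots,x_d$ stays irreducible over $L$, since $K'$ is algebraically closed in $L$. So (4.2) bounds its degree in $y$. If $y\in K'V_m$, it also bounds its degree in each $x_l$ by $C_1d^dm$. The separable extension $L/k(x)$ is simple, so (1) follows.

**Step 3.** Let $I_q$ be the kernel of $L\otimes_kL\to L\otimes_{K'^q}L$, so that $I_q=I_1^{[q]}$. The length of $O_{\mathfrak p}/I_1$ is at most $\mu=[L:K'(x_1,\dots,x_d)]$. Hence $\mathfrak p^{N\mu q}\subseteq I_qO_{\mathfrak p}$.

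Apply Lemma 4.3 to generators of $\mathfrak a_\Lambda$, with $\tau=\Lambda/t_2$ and $\mathfrak b=I_qO_{\mathfrak p}$. For large $q$, the last term of the composition series gives $G\in J_m$, with $m\le Cq/\Lambda$, that is nonzero in $O_{\mathfrak p}/I_q$ and is killed there by $\mathfrak p$.

The ring $L\otimes_{K'^q}L$ is Cohen–Macaulay with a unique minimal prime, so it injects into $O_{\mathfrak p}/I_q$. In this ring we therefore have $(t\otimes1)G=(1\otimes t)G$ for all $t\in K'$. Choose a $K'^q$-linear map $\lambda:L\to K'^q$ with $g_q=(\lambda\otimes1)G\neq0$. Then
$$tg_q=(\lambda\otimes1)\big((t\otimes1)G\big)\in K'^qV_m .\qquad∎$$

## 5. Proof of Main Theorem

*Proof of the Main Theorem.* Suppose that no $I_0$ and $p_0$ work. Then there is a sequence of proper Cox data with $d_1$ strictly increasing, in which the $i$-th datum is split, or has $p\ge i$, or satisfies the uniformization hypothesis.

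Applying Lemma 3.2 repeatedly, we may assume that
$$a(E)>0\quad\text{for every divisorial valuation }E\text{ of }L/K .\tag{5.1}$$
The process stops because the transcendence degree drops each time.

We use the conventions of §2.3; in particular $N$ is standard. Lemma 2.4 excludes alternative (1) of Proposition 4.2. So we can choose $\beta$ and $j_0$ with $\varepsilon(\beta)$ limited and $\varepsilon(\beta+j_0\vartheta)$ unlimited.

The function $d(t)$ is constant on the standard integers beyond some $t_1>\varepsilon(\beta)$. Hence $d(t_1)=d(\Lambda)$ for some unlimited $\Lambda$, and Proposition 4.5 applies with a standard constant. Below, $C$ and $c$ denote positive standard constants that may change. We write $\bar x=(x_1,\dots,x_d)$.

Fix $q=p^e$ and $m$ as in Proposition 4.5 (2). Put $A=K'S$ and $g=g_qs_0^m\in A_{m\beta}$. Then $\varphi^e(gA)\subseteq A$, and $m/(q-1)$ is infinitesimal.

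**Step 1: the limit fiber.** Let $Z$ be the normalization in $L$ of $\mathbb P^d_{K'}$, with coordinates $\bar x$. For $y\in L^\times\otimes\mathbb R$ define the height
$$\|y\|=\sum_\Gamma|\operatorname{ord}_\Gamma y|\deg\Gamma,$$
where $\Gamma$ runs over the prime divisors of $Z$. For $y\in L^\times$, it equals $2[L:K'(\bar x,y)]$ times the largest degree of a coefficient of the irreducible equation of $y$. Therefore
$$\|y\|\le Cm'\qquad\text{for }0\ne y\in K'V_{m'}.\tag{5.2}$$
The same bound holds for $s/s_0^{m'}$ if $s$ has degree $m'\beta$ and is integral over $A$, because a fixed element multiplies all powers of $s$ into $A$.

Let $F$ be the field of elements of limited height in the ultraproduct of the fields $L$. It is the algebraic closure there of the ordinary rational function field $K'(\bar x)$ over the ultraproduct $K'$. By §2.3 it is a finite extension of $K'(\bar x)$. It contains $V_{N+2}$, so it spreads out to $L$. If $p$ is limited, $x$ is a $p$-basis of $F$. Otherwise $F$ has characteristic zero.

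A regular $K'$-model of $F$ spreads out to schemes whose absolute differentials are locally free, with local bases $dz_1,\dots,dz_N$ given by elements $z_l\in F$. A regular system of parameters can be included among the $z_l$. When $p$ is unlimited, we take relative coordinates together with a $p$-basis of $K'$.

By (4.1) with $y=1$, we have $b/b'^q\in V_{(2N+2)q}$. Since also $b/b'\in V_2$, it follows from (5.2) that $b,b'\in F$.

A general member of a finite-dimensional space of functions has the largest polar divisor. So the poles of all elements of $V_{N+2}$ lie on a single divisor of limited degree.

Choose a regular model $B=K'[z,1/y_0]$ of $F$, generated by finitely many $z\in V_{N+2}$ including $x$. We choose the polynomial $y_0$ in $z$ so that $b$ is a unit and the $dx_l$ form a basis of the differentials.

**Step 2: the boundary has limited support.** Put
$$y_\Delta=\omega_0/\omega_\Delta=s_0^{-1}s_1\prod f_j^{d_j}.$$
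The vector $(d_j)$ is a convex combination of nonnegative rational solutions of $\sum d_j\deg f_j=\kappa$. So $\|y_\Delta\|$ is limited by (5.2).

Outside a set of prime divisors of limited total degree, $\mathcal O_{Z,\Gamma}$ is a localization of $B$ and contains $b'V_{N+2}$. Fix such a divisor $\Gamma$. By (4.1), $\mathcal O_{Z,\Gamma}$ contains all the $V_{m'}$. Hence a localization $A'$ of $A[1/s_0]$ has degree zero part $\mathcal O_{Z,\Gamma}$.

Apply Proposition 3.5 to $(A',g)$ and the inverse of a uniformizer. We obtain an extremal $w$ that extends $\operatorname{ord}_\Gamma$ and has $w(s_0)=0$. By (5.2), $\ell(w)$ is infinitesimal. Also
$$w(\omega)=1-w(s_1),\qquad\operatorname{ord}_\Gamma y_\Delta=w(s_1)+\sum d_jw(f_j).$$
If $\nu(w)=1$, this order is zero or at least $\gamma$. If $\nu(w)\le1/2$, extremality gives $w(s_1)>1/3$.

Thus the support of $\operatorname{div}y_\Delta$ has limited degree. It lies over the union of the hyperplane at infinity and a hypersurface $\{P=0\}$, where $P\in K'[\bar x]$ has limited degree.

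By [dJ] there are a finite extension $\widetilde F/F$ and a model $\widetilde Z\to\mathbb P^d$ of $\widetilde F$ that is smooth and projective over a finite extension of $K'$. Let $E_l$ be the components of the preimage of that union. After spreading out,
$$\operatorname{div}_{\widetilde Z}y_\Delta=\sum b_lE_l .$$
The $b_l$ are limited, since on $Z$ this divisor lies between limited multiples of the pullback of the union. Define
$$h_l=b_l-\operatorname{st}b_l,\qquad D=\sum h_lE_l,\qquad |h|=\max|h_l| .$$

Fix an effective ample divisor $H$ on the limit model $\widetilde Z$. The divisor $\sum b_lE_l$ has intersection number zero with $H^{d-1}$ and, if $d\ge2$, with each $E_lH^{d-2}$. These are standard linear equations, so $D$ satisfies them too. By the Hodge index theorem, $D\equiv0$.

Choose a multiple $P'$ of $P$, of limited degree, such that $H$ lies over $\{P'=0\}$ and the hyperplane at infinity. Replace $y_0$ by $y_0P'$.

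**Step 3: choosing valuations.** Take a standard $m_1$ with $y_0\in K'V_{m_1}$, and put
$$\sigma=s_0^{m_1+1}s_1s_2y_0\in A_{(m_1+3)\beta},\qquad\rho(w)=w(\sigma)+w(g)/m .$$
For every $y\in L^\times$ with $\|y\|>0$, there is an extremal $w$ for $(A,g)$ such that
$$w(y)<-c\|y\|\rho(w).\tag{5.3}$$
Indeed, suppose that $y^j(\sigma^mg)^{j'}$ is nonnegative at all extremal valuations. Then Proposition 3.5 and (5.2) give $j\|y\|\le Cj'm$. So it suffices to choose positive integers $j,j'$ with $j'm/j$ close to $\|y\|/(2C)$.

If $w(\sigma)=0$, then $w\ge0$ on $B$, and hence on the integral closure of $K'[\bar x,1/P']$. In that case $w(y_\Delta)=0$, and so $w(f_1)=0$.

Call an extremal $w$ *normalized* if $w(\sigma)>0$ and $\rho(w)=1$. Then $\nu(w)\le1$ and $\ell(w)$ is infinitesimal. Consequently $w(\omega_0)$ has a standard upper bound. Each element of $B$ has a standard lower bound on its value.

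The elements of $B$ with unlimited value form a prime ideal. If it were nonzero, we could choose a differential basis $dz$ at this prime with $z_1$ in the prime. Then $w(\omega_0/\operatorname{dlog}z)$ would be positive and unlimited, which is impossible. Therefore
$$u=\operatorname{st}\circ\,w$$
is a real valuation of $F/K'$, and $w(\omega_0)$ is limited.

Let $\widetilde w$ be any extension of $w|_L$ to the function field of $\widetilde Z$, and put $\widetilde u=\operatorname{st}\circ\,\widetilde w$. Writing $E_l$ as a difference of base point free divisors shows that $\operatorname{st}\widetilde w(E_l)=\widetilde u(E_l)$. We have
$$a(w)=w(\omega_0)-\sum b_l\widetilde w(E_l).\tag{5.4}$$

**Claim.** *Let $w$ be normalized.*

1. *If $\operatorname{st}a(w)>0$, then $\sum h_l\widetilde w(E_l)\le0$, with strict inequality when $w(f_1)>0$.*
2. *If $\operatorname{st}a(w)\le0$, then $\sum h_l\widetilde u(E_l)\le0$, with strict inequality when $u$ is nontrivial.*

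*Proof of Claim.* (1) We have $w(\omega)\ge a(w)>2\ell(w)$. So (3.1) holds, and $\nu(w)$ is not infinitesimal. It follows that $w(\omega_0)/\nu(w)$ is a standard integer and that the $\widetilde w(E_l)/\nu(w)$ are standard rational numbers. Comparing (3.1) with (5.4) gives
$$\sum n_jd_j-\operatorname{st}\sum n_jd_j=\sum h_l\widetilde w(E_l)/\nu(w).$$
Now apply Lemma 2.4.

(2) We may assume that $u$ is nontrivial. We first show that $u$ is uniformizable. This holds by Proposition 2.3 if $p$ is unlimited, and by assumption in the $\mathrm{LU}$ case. So suppose that $p$ is limited and the datum is split, say $\varphi^{e'}(Y)=1$.

Put $G=\varphi^{e'-1}(Y)(s_1/s_0)^{p-1}$. Then $G\in V_{p-1}\subseteq F$ and $\mathsf C(G\omega_0)=\omega_0$. Since $w(Y\omega)=p^{e'}w(\omega)-(p^{e'}-1)a(w)$, Lemma 2.1 gives
$$w(G\omega_0)\ge p\,w(\omega_0)-p\max\{a(w),0\}.\tag{5.5}$$

Suppose that $u$ is not Abhyankar. Its value group $\Gamma_u$ and residue field $k_u$ then satisfy $[\Gamma_u:p\Gamma_u][k_u:k_u^p]<p^N$. Hence $F$ has a $p$-basis $z$ such that $F$ is immediate over $F_1=F^p(z_1,\dots,z_{N-1})$. Write $G\omega_0=y\,dz$, and choose $y'\in F_1$ with $u(y-y')>u(y)$. Then $\mathsf C(y'dz)=0$. By Lemma 2.1,
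$$\operatorname{st}\big(p\,w(\omega_0)\big)\ge\operatorname{st}w\big((y-y')dz\big)>\operatorname{st}w(G\omega_0),$$
which contradicts (5.5). Thus $u$ is Abhyankar, and hence uniformizable.

Choose a regular local ring $R'$ of $F$, dominated by $u$, in which $x_1,\dots,x_N$, $b$ and $P$ are units times Laurent monomials in regular parameters $\pi_j$. Let $\Phi_j=\{\pi_j=0\}$ and $u_j=u(\pi_j)>0$. Complete the $\pi_j$ by units to a differential basis $z$. Then $\omega_0/\operatorname{dlog}z\in R'[1/\prod\pi_j]$, so
$$\operatorname{st}w(\omega_0)\ge u(\omega_0/\operatorname{dlog}z)\ge\sum u_j\Phi_j(\omega_0).\tag{5.6}$$

Spread out a neighborhood of the center of $u$. On it, $\operatorname{div}y_\Delta=\sum b'_j\Phi_j$ with limited $b'_j$. We have
$$\sum b_l\widetilde u(E_l)=\sum b'_ju_j .\tag{5.7}$$
To see this, take a normal model of $\widetilde F$ on which $\widetilde u$ has a center and which maps to both models. After spreading it out, the equality $\sum b_lE_l=\sum b'_j\Phi_j$ of pullbacks is a standard system of linear equations with integer coefficients. Each rational solution gives equal $\mathbb Q$-Cartier divisors on that model, and so satisfies (5.7). By linearity, every solution does.

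By (5.4), (5.6) and (5.7), we have $\sum u_j\operatorname{st}a(\Phi_j)\le\operatorname{st}a(w)\le0$. On the other hand, $a(\Phi_j)>0$ by (5.1). Therefore
$$0<\sum u_j\big(a(\Phi_j)-\operatorname{st}a(\Phi_j)\big)=-\sum h_l\widetilde u(E_l).$$
This proves the Claim.

**Step 4: $D=0$.** Suppose that $|h|>0$. Choose $\delta>0$ with $\delta/|h|$ infinitesimal. Since $D+\delta H$ is ample, there are a positive integer $M$ and a nonzero rational function $\widetilde y$ on $\widetilde Z$ with
$$\operatorname{div}\widetilde y+M(D+\delta H)\ge0 .\tag{5.8}$$
The negative part of $D$ has $H$-degree at least $|h|$. So the divisor of zeros of $\widetilde y$ has degree at least $cM|h|$. Consequently $\widetilde y$ has a pole of order at least $cM|h|$ along some component of $H+\sum E_l$.

The coefficients of the characteristic polynomial of $\widetilde y$ over $L$ are integral over $K'[\bar x,1/P']$. The pole order of such an element along that component is at most $C$ times its height. Hence some coefficient $y$ has $\|y\|\ge cM|h|$.

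Apply (5.3) to $y$. The resulting valuation has $w(y)<0$, so $w(\sigma)>0$, and we may normalize it. Some extension then satisfies $\widetilde w(\widetilde y)\le-cM|h|$. By (5.8),
$$\sum h_l\widetilde w(E_l)\ge c|h| .$$
It follows that $\sum h_l\widetilde u(E_l)>0$ as well. This contradicts whichever part of the Claim applies.

**Step 5: the contradiction.** By Lemma 4.1, $S_{\beta+j_0\vartheta}$ separates jets of unlimited order. By the last assertion of Proposition 4.5, the space
$$A_{\beta+j_0\vartheta}/(f_1^{j_0}s_0)\subseteq L$$
has unlimited dimension over $K'$.

This space contains an element $y$ of unlimited height $\mu$. Otherwise its polar divisors would be bounded by one divisor of limited degree. Multiplication by a polynomial of limited degree would then embed it in the sections of a line bundle on the normalization of $\mathbb P^d$ in $F$, and that space has standard dimension.

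Apply (5.3) to $y$. Since $w(y)\ge-j_0w(f_1)-w(s_0)$, we get $w(f_1)>0$. So $w(\sigma)>0$, and we normalize $w$. Then $w(y)\le-c\mu$.

Because $D=0$, the Claim forces $\operatorname{st}a(w)\le0$ and forces $u$ to be trivial. Thus all elements of $F^\times$ have infinitesimal value. By (5.4), so do $\omega_0$ and $dx$.

The irreducible equation of $y$ has coefficients in $K'[\bar x]$ of degree at most $\mu$. Their values are at least an infinitesimal multiple of $-\mu$. Hence its leading coefficient $Q\in K'V_\mu$ satisfies $w(Q)\ge c\mu$.

Take a sufficiently large power $q'$ of $p$, and put
$$z=g_{q'}\,Q^{\lfloor q'/(2\mu)\rfloor}.$$
Proposition 4.5 (2) gives $z\in K'^{q'}V_{q'}$ and $w(g_{q'})\ge-Cq'/\Lambda$. So $w(z)\ge cq'$. By (4.1),
$$zb=\sum z_\alpha^{q'}x^\alpha,\qquad z_\alpha\in b'K'V_{N+2}\subseteq F .$$
By (2.1) and Lemma 2.1, every nonzero $z_\alpha$ has $u(z_\alpha)\ge c$. This contradicts the triviality of $u$ and completes the proof. ∎

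*Proof of Theorems 1.2 and 1.3.* The assertions on coefficients follow from the Main Theorem and Proposition 3.3. Case (b) uses Proposition 2.3.

Suppose that no $\epsilon$ and $p_0$ give the gap in Theorem 1.3. Then there are pairs with log discrepancies $a_i>0$ decreasing to zero, where the $i$-th pair satisfies (a), (b), (d) or $p\ge i$. Apply the Main Theorem and Proposition 3.3 (3) to the DCC set $I\cup\{1-a_i\}$. For large $i$ the numbers $1-a_i$ lie in a finite set, which is a contradiction. ∎

*Proof of Corollary 1.4.* Suppose that the thresholds $t_i$ increase strictly. The coefficients of the divisors $\Delta_i+t_iM_i$ then lie in one DCC set. A component of $M_i$ containing a log canonical center has coefficient $d_i+t_im_i$ with $m_i>0$. After passing to a subsequence, $d_i$ and $m_i$ are nondecreasing. These coefficients then increase strictly, contrary to Theorem 1.2. ∎

Uniformization entered only in part (2) of the Claim, where the valuation has nonpositive log discrepancy for a limit of log canonical pairs. This suggests a problem that may be easier than local uniformization.

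**Question 5.1.** Let $\eta$ be a form with $E(\eta)\ge0$ for all divisorial valuations $E$, allowing real exponents as in §2.1. Is every real valuation $w$ with $w(\eta)\le0$ Abhyankar?
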